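\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Comment}[section]
\newcommand{\E}{\mathrm{E}}
\renewcommand{\Pr}{\mathrm{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cx}{\leq_{\mathrm{cx}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eqd}{\stackrel{d}{=}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\title{Gaussian Couplings and Multiplier Bootstrap in Every Norm\\ for Sums of High-Dimensional Sub-Gaussian Vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a normalized sum of $n$ independent sub-Gaussian vectors in $\RR^p$ can be coupled, as a whole, with the Gaussian vector of the same covariance, even when $p$ is nearly exponential in $n$. In every norm, a single coupling has relative error $\sqrt{(\log p)/n}$, up to a logarithm of this ratio. The covariance is arbitrary, and no density, functional inequality or independence of coordinates is assumed. High-dimensional Gaussian approximation thus extends from maxima to all Lipschitz statistics. The range $\log p=o(n)$ is exact and the rate is optimal up to the logarithm. With any heavier tail exponent, the conclusion fails already in polynomial dimension. We also show that the multiplier bootstrap is valid for every Lipschitz statistic. Applications concern maxima over very large classes and simultaneous bounds on false discoveries.
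\end{abstract}

\noindent\textit{AMS subject classifications:} 60F05, 62E17, 62F40.\\
\textit{Keywords:} strong approximation, convex order, high dimensionality, multiplier bootstrap.

\section{Introduction}

Consider independent centered random vectors $x_1,\dots,x_n$ in $\RR^p$, and put
\[
X:=\frac1{\sqrt n}\sum_{i=1}^n x_i,\qquad \Sigma:=\E[XX'],\qquad Y\sim N(0,\Sigma).
\]
Chernozhukov, Chetverikov and Kato \cite{CCK13} showed that $\max_jX_j$ and $\max_jY_j$ have nearly the same distribution even if $\log p$ grows like a power of $n$. Their bound was extended to rectangles and improved in \cite{CCK17,CCKK22,GZ,LM}, among others. It has now reached the rate $(\log p)^{3/2}/\sqrt n$, up to logarithms of $n$, for arbitrary correlations \cite{CCKK26}. These theorems describe one family of functionals of $X$. We ask whether $X$ \emph{itself} is close to a Gaussian vector when $p\gg n$.

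A positive answer must take the form of a coupling of $X$ and $Y$. The general coupling bounds, from Yurinskii \cite{Yur} to \cite{Zhai,EMZ,Bonis,FSWW,CMU}, lose a power of $p$. For example, if $\Sigma=I$ and $|x_i|$ is of order $\sqrt p$, the best of them bound $|X-Y|$ by $p/\sqrt n$. For $p\geq n$, taking $X$ and $Y$ independent does as well. Better bounds are known under structural conditions: independent coordinates, a Poincar\'e inequality \cite{CFP}, or log-concavity \cite{EMZ,FK}. The closest of these to our work is that of Fang and Koike \cite{FK}, whose coupling for log-concave laws controls all linear functionals. None of these conditions covers general discrete data with dependent coordinates.

Our \textit{first} main result is that a tail condition is enough. Suppose that every linear combination of the coordinates of $x_i$ is sub-Gaussian on the scale set by $\Sigma$. Then one coupling satisfies, for every norm on $\RR^p$,
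\begin{equation}\label{eq:intro}
\E\|X-Y\|\leq C\sqrt{\frac{\log p}{n}}\,\log\Big(e+\frac{n}{\log p}\Big)\,\E\|Y\|,
\end{equation}
where $C$ depends only on the sub-Gaussian constant.

Three features of this bound deserve mention. First, it covers every Lipschitz statistic, with no convexity or smoothness. Examples are the entire vector of order statistics, min--max statistics, and the eigenvalues of a symmetric matrix-valued sum. Second, the relative error vanishes whenever $\log p=o(n)$, and this range cannot be enlarged. Third, sub-Gaussian tails are the exact borderline. If tails $\exp(-t^2)$ are replaced by $\exp(-t^\alpha)$ with any $\alpha<2$, then even in polynomial dimension no coupling need improve asymptotically on the independent one.

The proof rests on an identity in law: a sub-Gaussian vector plus independent Gaussian noise equals a Gaussian vector plus conditionally Gaussian noise whose random covariance is \emph{bounded}. Under summation these covariances concentrate at a cost of only $\sqrt{\log p}$. The sum is then converted block by block, with the part already converted supplying the noise for the next block. Several ingredients are borrowed. We start from van Handel's convex-order form \cite{vH} of Talagrand's comparison theorem \cite{Tal}. The idea of completing a dominated vector to a Gaussian one by conditionally log-concave noise comes from the solution of Talagrand's convexity problem by Hua, Song and Tudose \cite{HST}; see also \cite{Song}. Averaging the random covariances of martingale embeddings is due to Eldan, Mikulincer and Zhai \cite{EMZ}. Zhai \cite{Zhai} absorbed summands one at a time into a growing Gaussian vector.

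Our \textit{second} main result couples $X$ and its multiplier bootstrap replicates with independent copies of $Y$. The bootstrap therefore calibrates any Lipschitz statistic chosen in advance, although the sample covariance matrix is inconsistent in operator norm.

We give two applications. For the maximum over a class of linear functionals with Gaussian width $w$, we obtain Kolmogorov error $w^2/\sqrt n$ up to powers of $\log(pn)$, where the bounds for rectangles give $w^3/\sqrt n$. We also obtain simultaneous bounds on the number of false discoveries in multiple testing.

\subsection{Organization of the paper}
Section~\ref{sec:coupling} contains the coupling and the lower bounds, and Section~\ref{sec:boot} treats the bootstrap. Sections~\ref{sec:max} and~\ref{sec:fdp} contain the applications. Appendix~\ref{app:prelim} lists the known results we use, and Appendices~\ref{app:coupling} and~\ref{app:rest} give the proofs.

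\subsection{Notation}
We assume $n,p\geq3$. From now on $c,C$ are positive universal constants that may change between occurrences. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_{\op}$ for the operator norm and $\preceq$ for the positive semidefinite order. The letter $G$ denotes a standard Gaussian vector. The relation $U\cx V$ means that $\E f(U)\leq\E f(V)$ for all convex $f$. It is preserved by linear maps and by sums of independent vectors, and $AG\cx\|A\|_{\op}G$ for every square matrix $A$. The \emph{rank} of a seminorm $\|\cdot\|$ is the codimension of its kernel. Finally,
\[
\|U\|_{(q)}:=(\E\|U\|^q)^{1/q},\qquad h(t):=t\log(e+1/t).
\]
The function $h$ is increasing, and $h(at)\leq ah(t)$ for $a\geq1$.

\section{Gaussian Couplings for Sub-Gaussian Sums}\label{sec:coupling}

We work under the following condition.
\begin{itemize}
\item[(SG)] There are $B_1,\dots,B_n>0$ such that $\E\exp(v'x_i)\leq\exp(B_i^2\,v'\Sigma v/2)$ for all $v\in\RR^p$ and all $i$.
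\end{itemize}
Put $B:=(n^{-1}\sum_iB_i^4)^{1/4}$, which is necessarily at least one. The condition is preserved by linear maps, and $\Sigma$ may be singular.

The coupling is built from the next identity. By Lemma~\ref{lem:vH}, it applies to every centered sub-Gaussian vector after rescaling.

\begin{theorem}[Gaussian Mixture Identity]\label{thm:mix}
Let $x$ be a random vector in $\RR^d$ with $x\cx G$. There is a random pair $(g,\Lambda)$, with $g\sim N(0,I)$, $0\preceq\Lambda\preceq I$ and $\E\Lambda=\Cov(x)$, such that
\begin{equation}\label{eq:mix}
x+G\eqd g+\Lambda^{1/2}G .
\end{equation}
Here $G$ is independent of $x$ on the left and of $(g,\Lambda)$ on the right.
\end{theorem}

\begin{theorem}[\textbf{Main Result 1: Gaussian Coupling in Every Norm}]\label{thm:main}
Under (SG) there is a coupling of $X$ and $Y$ with the following property. For all $k\geq1$ and $q\geq1$, and every seminorm $\|\cdot\|$ on $\RR^p$ of rank at most $k$,
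\begin{equation}\label{eq:main}
\|X-Y\|_{(q)}\leq CB^4\,h\bigg(\sqrt{\frac{q+\log k}{n}}\bigg)\,\|Y\|_{(q)}.
\end{equation}
\end{theorem}

The coupling depends neither on the seminorm nor on $q$, and $p$ does not appear in the bound. Taking $k=p$ and $q=1$ gives (\ref{eq:intro}). For a seminorm $\|\cdot\|$, define
\begin{equation}\label{eq:eps}
\sigma:=\sup_{|u|\leq1}\|\Sigma^{1/2}u\|,\qquad
\eps_n:=B^4\,h\bigg(\sqrt{\frac{\log(pn)}{n}}\bigg)\big(\E\|Y\|+\sigma\sqrt{\log n}\big).
\end{equation}

\begin{corollary}\label{cor:main}
Let $\bar\sigma^2:=\max_j\Sigma_{jj}$. The coupling of Theorem~\ref{thm:main} satisfies:
\begin{itemize}
\item[(a)] $\Pr(\|X-Y\|>C\eps_n)\leq n^{-2}$ for every seminorm;
\item[(b)] $\E\max_{j\leq p}|X_j-Y_j|\leq CB^4\bar\sigma(\log p)(\log n)/\sqrt n$;
\item[(c)] $\E[(X-Y)(X-Y)']\preceq CB^8n^{-1}(\log n)^2\,\Sigma$, whatever the value of $p$.
\end{itemize}
\end{corollary}

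If $\psi$ is $1$-Lipschitz for $\|\cdot\|$, part (a) bounds $|\psi(X+\mu)-\psi(Y+\mu)|$. It does so on one event for all such $\psi$ and all $\mu\in\RR^p$.

\begin{proposition}[Sharpness]\label{prop:lower}
\begin{itemize}
\item[(a)] Let $n\geq C$ and $n^4\leq p\leq e^n$. There are i.i.d.\ vectors with $\Sigma=I$, satisfying (SG) with $B=5/4$, such that under every coupling
\[
\Pr\Big(\max_{j\leq p}|X_j-Y_j|\geq c\,\frac{\log p}{\sqrt n}\Big)\geq\frac12 .
\]
\item[(b)] Fix $0<\alpha<2$ and $a>2/(2-\alpha)$, and let $n\to\infty$ with $p\geq n^a$. There are i.i.d.\ centered vectors in $\{-1,1\}^p$ with $\Sigma=I$ and
\[
(\E|v'x_i|^q)^{1/q}\leq2q^{1/\alpha}|v|\quad\text{for all }v\in\RR^p,\ q\geq1,
\]
such that every coupling has $\E|X-Y|^2\geq(2-o(1))p$. Moreover, some nonzero seminorm has $\|Y\|_{(2)}=o(\|X\|_{(2)})$.
\end{itemize}
\end{proposition}

\begin{remark}[What is and is not optimal]
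Since $\E\max_j|Y_j|$ is of order $\sqrt{\log p}$ in part (a), the factor $\sqrt{(\log p)/n}$ in (\ref{eq:intro}) is needed. So is the condition $\log p=o(n)$; for $p>e^n$, use the first $\lfloor e^n\rfloor$ coordinates. We do not know whether the logarithm in $h$ can be removed, and we have not optimized the power of $B$.
\end{remark}

\begin{remark}[Joint and coordinatewise tails]
The theorems for maxima in \cite{CCK13,CCKK26} restrict only the tails of individual coordinates, so Theorem~\ref{thm:main} does not contain them. Part (b) shows that coordinatewise conditions cannot yield a coupling of the whole vector.
\end{remark}

\subsection{Examples}

\textit{Bounded scores.} Let $x_i=z_is_i$ be i.i.d.\ and centered. Suppose that $(\E|v'z_i|^q)^{1/q}\leq C_1\sqrt q\,(\E|v'z_i|^2)^{1/2}$ for all $v$ and $q\geq2$, that $|s_i|\leq1$, and that $\E[s_i^2\mid z_i]\geq c_1>0$. Then $|v'x_i|\leq|v'z_i|$ and $\Sigma\succeq c_1\E[z_iz_i']$, so (SG) holds with $B$ depending only on $c_1$ and $C_1$. The dependence of $s_i$ on $z_i$ is otherwise arbitrary. This covers the scores of quantile and Huber regression with a sub-Gaussian random design, discrete or not.

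\textit{Errors with four moments.} Let $x_i=z_iu_i$, where the $z_i$ are i.i.d.\ and satisfy (SG) with a fixed constant $B_0$. Let the scalars $u_i$ be i.i.d.\ and independent of the $z_i$, with $\E u_i^2=1$ and $\E u_i^4$ bounded. Put $\hat\sigma^2:=n^{-1}\sum_iu_i^2=1+O_{\Pr}(n^{-1/2})$. Given the $u_i$, condition (SG) holds with $B_i=B_0|u_i|/\hat\sigma$, so that $B=O_{\Pr}(1)$. Theorem~\ref{thm:main}, applied conditionally, couples $X$ with $\hat\sigma Y$. Hence $\|X-Y\|=O_{\Pr}\big(h(\sqrt{(\log p)/n})\big)\,\E\|Y\|$ for every seminorm.

\section{Gaussian Multiplier Bootstrap}\label{sec:boot}

In this section all $x_i$ have covariance $\Sigma$ and satisfy (SG) with $B_i=B$. Let $e_{il}$ be independent $N(0,1)$ multipliers, independent of the data, and let $\bar x$ be the sample mean. Define $X^{(0)}:=X$ and
\[
X^{(l)}:=\frac1{\sqrt n}\sum_{i=1}^ne_{il}(x_i-\bar x),\qquad l=1,\dots,K.
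\]
Given a statistic $\psi$ and a level $\alpha=j/(K+1)$ with $j\in\{1,\dots,K\}$, let $\hat c$ be the $j$th largest of $\psi(X^{(1)}),\dots,\psi(X^{(K)})$.

\begin{theorem}[\textbf{Main Result 2: Bootstrap for Lipschitz Statistics}]\label{thm:boot}
Let $1\leq K\leq n^{1/4}$. The vectors $X^{(0)},\dots,X^{(K)}$ can be coupled with independent $N(0,\Sigma)$ vectors $Y^{(0)},\dots,Y^{(K)}$ so that, for every seminorm,
\[
\Pr\Big(\max_{0\leq l\leq K}\|X^{(l)}-Y^{(l)}\|>\eps\Big)\leq\frac Cn,\qquad\text{where }\eps:=CK^2\eps_n .
\]
Consequently, for every nonrandom $\psi$ that is $1$-Lipschitz for $\|\cdot\|$,
\begin{equation}\label{eq:size}
\Pr(\psi(X)>\hat c+2\eps)\leq\alpha+C/n,\qquad \Pr(\psi(X)\geq\hat c-2\eps)\geq\alpha-C/n,
\end{equation}
and
\begin{equation}\label{eq:size2}
|\Pr(\psi(X)>\hat c)-\alpha|\leq\sup_{t\in\RR}\Pr(|\psi(Y)-t|\leq2\eps)+C/n .
\end{equation}
\end{theorem}

\begin{remark}[The statistic must be fixed in advance]
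Given the data, the replicates lie in a subspace of dimension at most $n$. When $\Sigma=I$ and $p\gg n$, their conditional law is therefore far from that of $Y$. The theorem says that a Lipschitz statistic chosen before seeing the data does not detect this. Note that (\ref{eq:size}) needs no anti-concentration.
\end{remark}

\section{Application: Maxima over Large Classes}\label{sec:max}

Let $\mathcal V\subset\RR^p$ be any nonempty set with $v'\Sigma v=1$ for all $v\in\mathcal V$. Put
\[
w:=\E\sup_{v\in\mathcal V}|v'Y|,\qquad
\rho_{\mathcal V}:=\sup_{t\in\RR}\Big|\Pr\Big(\sup_{v\in\mathcal V}v'X\leq t\Big)-\Pr\Big(\sup_{v\in\mathcal V}v'Y\leq t\Big)\Big|.
\]
For finite $\mathcal V$, Corollary 2 of \cite{CCKK26} bounds $\rho_{\mathcal V}$ by $w\log|\mathcal V|/\sqrt n$, up to logarithms of $n$. This is at least of order $w^3/\sqrt n$. The coupling removes the cardinality of $\mathcal V$ from the bound.

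\begin{theorem}[Maxima over Arbitrary Classes]\label{thm:max}
Under (SG),
\[
\rho_{\mathcal V}\leq CB^4\,w\,(w+\sqrt{\log n})\sqrt{\frac{\log(pn)}n}\,\log n .
\]
Conversely, let $w_n\leq\sqrt n$ and $w_n^4/n\to\infty$. There are i.i.d.\ examples with $B=\sqrt2$, $p\leq Cn^3$ and $w$ of order $w_n$ for which $\liminf_n\rho_{\mathcal V}\geq1/2$.
\end{theorem}

\begin{remark}[Best subset statistics]
Let $\mathcal V$ consist of all normalized vectors with at most $s$ nonzero entries. The supremum is then the largest score statistic over subsets of size $s$, which governs spurious correlations \cite{FSZ}. Its Gaussian version is a maximum of at most $p^s$ chi variables with at most $s$ degrees of freedom, so $w\leq C\sqrt{s\log p}$. Hence
\[
\rho_{\mathcal V}\leq CB^4\,s\,(\log(pn))^{3/2}(\log n)/\sqrt n .
\]
Up to logarithms, this allows $s=o(n^{1/2})$, whereas the bounds for rectangles allow $s=o(n^{1/3})$.
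\end{remark}

\section{Application: Simultaneous Bounds on False Discoveries}\label{sec:fdp}

We observe $\mu+x_i$, with $x_i$ as in Section~\ref{sec:boot}, and test $H_j:\mu_j\leq0$ with the statistics $t_j:=\sqrt n\mu_j+X_j$. The maximum calibrates the probability of one false rejection. To bound the proportion of false rejections, one needs the joint law of all order statistics, which results for a fixed rank, such as \cite{SF}, do not provide.

Write $y_{(1)}\geq\dots\geq y_{(p)}$ for the ordered coordinates of $y$. Following \cite{Mein,BNR}, fix reference values $\tau_1\geq\dots\geq\tau_p$ and take $\psi(y):=\max_k(y_{(k)}-\tau_k)$. Let $\hat c$ and $\eps$ be as in Theorem~\ref{thm:boot} for the maximum norm, so that
\[
\eps\leq CK^2B^4\bar\sigma\log(pn)(\log n)/\sqrt n .
\]
The replicates, and hence $\hat c$, can be computed without knowing $\mu$.

\begin{corollary}[Control of All Generalized Error Rates at Once]
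Let $\delta\geq2\eps$. With probability at least $1-\alpha-C/n$, the following holds for all $k\leq p$ simultaneously: fewer than $k$ true hypotheses have $t_j>\tau_k+\hat c+\delta$.
\end{corollary}

Indeed, $\psi$ is $1$-Lipschitz for the maximum norm. By (\ref{eq:size}), with the stated probability we have $X_{(k)}\leq\tau_k+\hat c+\delta$ for all $k$, and $t_j\leq X_j$ whenever $H_j$ is true. If $K$, $B$ and $\bar\sigma$ are bounded, any fixed $\delta>0$ is eventually admissible when $(\log(pn)\log n)^2=o(n)$.

\appendix

\section{Preliminaries}\label{app:prelim}

\begin{lemma}[Sub-Gaussian Comparison; {\cite[Theorem 1.1]{vH}, see also \cite{ST}}]\label{lem:vH}
There is a universal constant $C_0\geq1$ with the following property. If $\E x=0$ and $\Pr(|v'x|>t)\leq2e^{-t^2/2}$ for all $t\geq0$ and all unit vectors $v$, then $x\cx C_0G$.
\end{lemma}

\begin{lemma}[Contraction; \cite{Caf}]\label{lem:caf}
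A probability measure on $\RR^d$ with a positive log-concave density relative to $N(0,I)$ is the law of $T(G)$ for some $1$-Lipschitz map $T:\RR^d\to\RR^d$.
\end{lemma}

\begin{lemma}[Sampling; {\cite[Theorem 4]{Hoe}, \cite{GN}}]\label{lem:hoe}
Let $S$ and $\tilde S$ be sums of $m$ draws from a finite list of vectors, made without and with replacement, respectively. Then $S\cx\tilde S$.
\end{lemma}

\begin{lemma}[Anti-Concentration; {\cite[Lemma 2.1]{CCK13}}]\label{lem:anti}
Let $M$ be the maximum of finitely many jointly Gaussian $N(0,1)$ variables. Then $\Pr(|M-t|\leq\delta)\leq C\delta(\E M+1)$ for all $t\in\RR$ and $\delta>0$.
\end{lemma}

\begin{lemma}[Matrix Concentration]\label{lem:matrix}
Let $H_i$ be independent centered random matrices with $\|H_i\|_{\op}\leq c_i$. Let $\Pi$ be an orthogonal projection of rank at most $k$, where $k\geq1$. For $q\geq1$ and $r:=q+\log k$,
\[
\Big(\E\Big\|\sum_i\Pi H_i\Big\|_{\op}^q\Big)^{1/q}\leq C\sqrt r\,\Big(\sum_ic_i^2\Big)^{1/2}.
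\]
\end{lemma}

\begin{proof}
Let $\|\cdot\|_{S}$ be the Schatten norm of order $2r\geq2$. For fixed matrices $A_i$ and independent random signs $\epsilon_i$, the noncommutative Khintchine inequality \cite[Section 9.8]{Pis} gives
\[
\Big(\E\Big\|\sum_i\epsilon_iA_i\Big\|_{S}^{2r}\Big)^{1/(2r)}\leq C\sqrt r\,\Big(\sum_i\|A_i\|_{S}^2\Big)^{1/2}.
\]
Symmetrize and apply this conditionally with $A_i=\Pi H_i$. It remains to note that $q\leq 2r$, that $\|\cdot\|_{\op}\leq\|\cdot\|_S$, and that $\|\Pi H_i\|_S\leq k^{1/(2r)}c_i\leq\sqrt e\,c_i$.
\end{proof}

\section{Proofs for Section \ref{sec:coupling}}\label{app:coupling}

\subsection{Proof of Theorem \ref{thm:mix}}

\textbf{Step 1.} (Reduction.) Let $\mathcal M$ be the set of laws of $x$ for which (\ref{eq:mix}) holds with some pair $(g,\Lambda)$ satisfying $g\sim N(0,I)$ and $0\preceq\Lambda\preceq I$. The relation $\E\Lambda=\Cov(x)$ then follows by comparing covariances. The laws of such pairs form a weakly compact set, and $(g,\Lambda,y)\mapsto g+\Lambda^{1/2}y$ is continuous. Hence $\mathcal M$ is weakly closed.

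The conditional expectations of $x$ on suitable finite $\sigma$-fields converge to $x$, and they remain dominated by $G$ by Jensen's inequality. We may thus assume that $x$ takes values $a_1,\dots,a_N$ with probabilities $\pi_1,\dots,\pi_N>0$. It suffices to approximate this law by members of $\mathcal M$.

\textbf{Step 2.} (A log-concave partition of unity.) For $\theta=(s_j,u_j)_{j\leq N}\in(\RR\times\RR^d)^N$, put
\[
f_\theta(y):=\log\sum_{j}e^{s_j+u_j'y},\qquad
\Psi(\theta):=\E f_\theta(G)-\sum_j\pi_j(s_j+u_j'a_j).
\]
The function $f_\theta$ is convex and $f_\theta(a_j)\geq s_j+u_j'a_j$. Since $x\cx G$, it follows that $\Psi\geq0$. For $\delta>0$, the smooth function $\Psi(\theta)+\delta(1+|\theta|^2)^{1/2}$ therefore attains its minimum, and $|\nabla\Psi|\leq\delta$ at a minimizer.

At such a minimizer, set $w_j(y):=\exp(s_j+u_j'y-f_\theta(y))$. These functions are positive and log-concave, and they sum to one. Moreover,
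\[
\partial_{s_j}\Psi=\E w_j(G)-\pi_j,\qquad \nabla_{u_j}\Psi=\E[Gw_j(G)]-\pi_ja_j .
\]
Let $\tilde\pi_j:=\E w_j(G)$, let $\nu_j$ have density $w_j/\tilde\pi_j$ relative to $N(0,I)$, and let $\tilde a_j$ be the mean of $\nu_j$. Then $\sum_j\tilde\pi_j\nu_j=N(0,I)$, and $(\tilde\pi_j,\tilde a_j)\to(\pi_j,a_j)$ as $\delta\to0$. Let $J$ be a random index with $\Pr(J=j)=\tilde\pi_j$. It remains to show that the law of $\tilde x:=\tilde a_J$ lies in $\mathcal M$.

\textbf{Step 3.} (Completing the noise.) By Lemma~\ref{lem:caf}, $\nu_j$ is the law of $T_j(G)$ for a $1$-Lipschitz map $T_j$. Let $W$ and $\tilde W$ be independent Brownian motions in $\RR^d$, independent of $J$. Then $g:=T_J(W_1)\sim N(0,I)$. For $t<1$, let $\Gamma_t$ be the Jacobian of $y\mapsto\E T_j(y+\sqrt{1-t}\,G)$, evaluated at $j=J$ and $y=W_t$. Then $\|\Gamma_t\|_{\op}\leq1$, and It\^o's formula gives
\[
g=\tilde x+\int_0^1\Gamma_t\,dW_t .
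\]
Put $R:=\int_0^1(I-\Gamma_t\Gamma_t')^{1/2}d\tilde W_t$. We have
\begin{equation}\label{eq:twoways}
\tilde x+\Big(\int_0^1\Gamma_t\,dW_t+R\Big)=g+R .
\end{equation}
Given $J$, the bracket is the value at time one of a continuous martingale with quadratic covariation $tI$. By L\'evy's characterization, it is standard Gaussian and independent of $J$, hence of $\tilde x$.

On the other hand, $g$ is a function of $(J,W)$. Given $(J,W)$, the vector $R$ is $N(0,\Lambda)$ with $\Lambda:=I-\int_0^1\Gamma_t\Gamma_t'\,dt$, and $0\preceq\Lambda\preceq I$. Thus (\ref{eq:twoways}) is the identity (\ref{eq:mix}) for $\tilde x$. \qed

\subsection{Two coupling lemmas}

In this subsection and the next, $\|\cdot\|$ is a seminorm on $\RR^d$ of rank at most $k$. We let $\Pi$ be the orthogonal projection onto the orthogonal complement of its kernel, and we put $r:=q+\log k$. None of the constructions depends on $\|\cdot\|$ or $q$.

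For a fixed matrix $A$, the covariance of $\Pi AG$ is at most $\|\Pi A\|_{\op}^2\Pi$. Since $\|y\|=\|\Pi y\|$, Jensen's inequality gives
\begin{equation}\label{eq:ideal}
\|AG\|_{(q)}\leq\|\Pi A\|_{\op}\,\|G\|_{(q)} .
\end{equation}

\begin{lemma}[Absorbing a Block]\label{lem:block}
Let $\xi_i\cx b_iG$ be finitely many independent vectors with $b_i>0$, and put $s:=\sum_ib_i^2$. Let $Z\sim N(0,\Omega)$ be independent of them, with $\Omega\succeq sI$, and let $v>s$. From $Z+\sum_i\xi_i$ and independent auxiliary randomness, one can construct $Z^+\sim N(0,vI)$ such that
\[
\Big\|Z+\sum_i\xi_i-Z^+\Big\|_{(q)}\leq\frac{(\E\|\Pi H\|_{\op}^q)^{1/q}}{\sqrt{v-s}}\,\|G\|_{(q)},
\qquad H:=\Omega+\sum_ib_i^2\Lambda_i-vI .
\]
Here the $\Lambda_i$ are independent, $0\preceq\Lambda_i\preceq I$ and $b_i^2\,\E\Lambda_i=\Cov(\xi_i)$.
\end{lemma}

\begin{proof}
In law, $Z$ is a sum of independent vectors with laws $N(0,b_i^2I)$ and $N(0,\Omega-sI)$. Apply Theorem~\ref{thm:mix} to each $\xi_i/b_i$ and add the conditionally Gaussian terms. This gives
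\begin{equation}\label{eq:block}
Z+\sum_i\xi_i\eqd\sum_ib_ig_i+Q^{1/2}G,\qquad Q:=\Omega-sI+\sum_ib_i^2\Lambda_i,
\end{equation}
where the pairs $(g_i,\Lambda_i)$ and $G$ are independent. Sample these variables from their conditional law given that the right side equals $Z+\sum_i\xi_i$. Then (\ref{eq:block}) holds almost surely.

Let $a:=\sqrt{v-s}$ and $Z^+:=\sum_ib_ig_i+aG$. Then $Z^+\sim N(0,vI)$. Since $H=Q-a^2I$,
\[
Z+\sum_i\xi_i-Z^+=(Q^{1/2}-aI)G=H(Q^{1/2}+aI)^{-1}G .
\]
The inverse has operator norm at most $1/a$. Apply (\ref{eq:ideal}) conditionally on $Q$.
\end{proof}

\begin{lemma}[Summands of Equal Size]\label{lem:chain}
Let $\zeta_1,\dots,\zeta_m$ be independent, with $\zeta_i\cx G$ and $\sum_i\Cov(\zeta_i)=\kappa mI$ for some $\kappa\in(0,1]$. Then $\sum_i\zeta_i$ can be coupled with $Z\sim N(0,\kappa mI)$ so that
\[
\Big\|\sum_i\zeta_i-Z\Big\|_{(q)}\leq\frac C\kappa\sqrt r\,\log\Big(e+\frac{\kappa m}r\Big)\|G\|_{(q)} .
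\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} (Construction.) Starting from $v_0:=2$, define
\[
m_l:=\min\Big\{\lfloor v_{l-1}/2\rfloor,\ m-\sum_{j<l}m_j\Big\},\qquad v_l:=v_{l-1}+\kappa m_l,
\]
and stop at the index $L$ for which $m_1+\dots+m_L=m$. Then $v_L=2+\kappa m$, and $v_l\geq(1+\kappa/4)v_{l-1}$ for $l<L$.

Split $\{1,\dots,m\}$ uniformly at random into blocks $I_1,\dots,I_L$ of these sizes, independently of the $\zeta_i$, and condition on the split. Take $Z_0\sim N(0,2I)$ independent of everything else. Suppose that $Z_{l-1}\sim N(0,v_{l-1}I)$ has been constructed and is independent of the summands in $I_l,\dots,I_L$. Apply Lemma~\ref{lem:block} to $Z_{l-1}$ and $(\zeta_i)_{i\in I_l}$, with $b_i=1$ and $v=v_l$. This produces $Z_l\sim N(0,v_lI)$, independent of the summands in the later blocks. With $D_l:=Z_{l-1}+\sum_{i\in I_l}\zeta_i-Z_l$, we have
\begin{equation}\label{eq:telescope}
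\sum_i\zeta_i=Z_L-Z_0+\sum_{l=1}^LD_l .
\end{equation}
The conditional law of $Z_L$ does not depend on the split. Hence $Z:=(\kappa m/v_L)^{1/2}Z_L$ has the required law. Both $\|Z_L-Z\|_{(q)}$ and $\|Z_0\|_{(q)}$ are at most $\sqrt2\,\|G\|_{(q)}$.

\textbf{Step 2.} (One block.) At stage $l$ we have $v-s=v_l-m_l\geq m_l$, and
\[
H=\sum_{i\in I_l}(\Lambda_i-\kappa I)=\sum_{i\in I_l}\big(\Lambda_i-\Cov(\zeta_i)\big)+\sum_{i\in I_l}\big(\Cov(\zeta_i)-\kappa I\big).
\]
Every term has operator norm at most one. In particular, $\|H\|_{\op}\leq m_l$. Given the split, the first sum on the right has independent centered terms. The second consists of $m_l$ draws without replacement from a list with mean zero. Lemmas~\ref{lem:hoe} and~\ref{lem:matrix} therefore give $(\E\|\Pi H\|_{\op}^q)^{1/q}\leq C\sqrt{rm_l}$, where the expectation now includes the split. By Lemma~\ref{lem:block},
\[
\|D_l\|_{(q)}\leq C\min\{\sqrt r,\sqrt{m_l}\}\,\|G\|_{(q)}\leq C\min\{\sqrt r,\sqrt{v_{l-1}}\}\,\|G\|_{(q)} .
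\]

\textbf{Step 3.} (Summation.) By geometric growth, the sum of $\sqrt{v_{l-1}}$ over the stages with $v_{l-1}\leq r$ is at most $C\sqrt r/\kappa$. The number of other stages is at most $C\kappa^{-1}\log(e+\kappa m/r)$. The claim follows from (\ref{eq:telescope}).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\textbf{Step 1.} (Normalization.) All $x_i$ lie in the range of $\Sigma$, which we may assume is nonzero. Pulling a seminorm back by a linear map does not increase its rank. We may therefore work in $\RR^d$ with $\Sigma=I$.

By (SG), Chernoff's bound and Lemma~\ref{lem:vH}, the vectors $\xi_i:=x_i/\sqrt n$ satisfy $\xi_i\cx b_iG$ with $b_i:=C_0B_i/\sqrt n$. Put
\[
\beta:=\sum_ib_i^2,\qquad \eta:=\Big(\sum_ib_i^4\Big)^{1/2}=\frac{C_0^2B^2}{\sqrt n}.
\]
Since $\Cov(\xi_i)\preceq b_i^2I$, we have $1\leq\beta\leq C_0^2B^2$. It thus suffices to prove
\begin{equation}\label{eq:goal}
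\|X-Y\|_{(q)}\leq C\beta\,h(\eta\sqrt r)\,\|G\|_{(q)} .
\end{equation}
If $\eta>1$, any coupling satisfies (\ref{eq:goal}), because $X\cx\sqrt\beta\,G$. Assume that $\eta\leq1$.

Let $\mathcal J:=\{i:b_i>4\eta\}$. Then $s:=\sum_{i\in\mathcal J}b_i^2\leq\eta^2/(4\eta)^2=1/16$. Hence the covariance $\Omega$ of $S:=\sum_{i\notin\mathcal J}\xi_i$ satisfies $\frac{15}{16}I\preceq\Omega\preceq I$.

\textbf{Step 2.} (Small summands.) Group the indices outside $\mathcal J$ consecutively, closing a group as soon as its sum of $b_i^2$ reaches $16\eta^2$. Every group has $\sum b_i^2\leq32\eta^2$, and the number of groups is $m\leq1+\beta/(16\eta^2)$.

Let $\zeta_j$ be the sum of the $\xi_i$ in group $j$, multiplied by $(6\eta)^{-1}\Omega^{-1/2}$. Since $32\cdot\frac{16}{15}\leq36$, we have $\zeta_j\cx G$. Also $\sum_j\Cov(\zeta_j)=\kappa mI$, where
\[
\kappa m=\frac1{36\eta^2},\qquad 1\leq\frac1\kappa=36\eta^2m\leq39\beta .
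\]
Apply Lemma~\ref{lem:chain} with the seminorm $y\mapsto\|\Omega^{1/2}y\|$, and note that $\|\Omega^{1/2}G\|_{(q)}\leq\|G\|_{(q)}$. We obtain $Z\sim N(0,\Omega)$, independent of $(\xi_i)_{i\in\mathcal J}$, with
\[
\|S-Z\|_{(q)}\leq C\beta\eta\sqrt r\,\log\Big(e+\frac1{\eta^2r}\Big)\|G\|_{(q)}\leq C\beta\,h(\eta\sqrt r)\,\|G\|_{(q)} .
\]

\textbf{Step 3.} (Large summands.) Apply Lemma~\ref{lem:block} to $Z$ and $(\xi_i)_{i\in\mathcal J}$ with $v=1$, and let $Y:=Z^+$. Here $H=\sum_{i\in\mathcal J}b_i^2(\Lambda_i-\E\Lambda_i)$. Lemma~\ref{lem:matrix} gives
\[
\Big\|Z+\sum_{i\in\mathcal J}\xi_i-Y\Big\|_{(q)}\leq C\eta\sqrt r\,\|G\|_{(q)} .
\]
Together with Step 2, this proves (\ref{eq:goal}). \qed

\begin{remark}[Conditional use]\label{rem:meas}
We sometimes apply the theorem conditionally on a finite-dimensional parameter, on which the marginal laws and $B$ depend continuously. The left side of (\ref{eq:main}) is weakly lower semicontinuous in the coupling. The admissible couplings thus form nonempty compact sets with a closed graph in the parameter, so one can be selected measurably.
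\end{remark}

\subsection{Proof of Corollary \ref{cor:main}}
Gaussian concentration gives $\|Y\|_{(q)}\leq\E\|Y\|+C\sigma\sqrt q$. Part (a) follows from Markov's inequality and (\ref{eq:main}) with $q=2\log n$ and $k=p$. For (b), take $q=1$ and use $\E\max_j|Y_j|\leq C\bar\sigma\sqrt{\log p}$. For (c), take $q=2$ and the rank-one seminorms $y\mapsto|v'y|$. \qed

\subsection{Proof of Proposition \ref{prop:lower}}

(a) Let all $x_{ij}$ be independent, equal to $2$ with probability $1/5$ and to $-1/2$ otherwise. Their first three moments are $0$, $1$ and $3/2$. Hoeffding's lemma gives (SG) with $B=5/4$. There is $c_1\in(0,1/3]$ such that $\log\E e^{tx_{ij}}\geq t^2/2+t^3/5$ for $0\leq t\leq c_1$. Take $\lambda:=c_1\sqrt{\log p}\leq c_1\sqrt n$. Then
\[
\log\E e^{\lambda X_1}-\log\E e^{\lambda Y_1}\geq\frac{\lambda^3}{5\sqrt n}.
\]
For $U=X$ and for $U=Y$, we have $\E e^{\lambda U_1}\geq1$ and $\E e^{2\lambda U_1}\leq e^{4\lambda^2}\leq\sqrt p$. The ratio $p^{-1}\sum_je^{\lambda U_j}/\E e^{\lambda U_1}$ thus has mean one and variance at most $p^{-1/2}\leq n^{-2}$. By Chebyshev's inequality, under any coupling both ratios lie within $2/n$ of one with probability at least $1/2$. On this event,
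\[
\lambda\max_j|X_j-Y_j|\geq\log\sum_je^{\lambda X_j}-\log\sum_je^{\lambda Y_j}\geq\frac{\lambda^3}{5\sqrt n}-\frac Cn .
\]
This proves (a).

(b) Let $m$ be the least even integer with $m\geq p^{\alpha/2}$. Take a uniformly random polynomial of degree less than $m$ over the field with $2^{\lceil\log_2p\rceil}$ elements. Evaluate it at $p$ distinct points and keep one bit of each value. This gives a vector $x_i$ of $m$-wise independent symmetric signs that takes at most $(2p)^m$ values.

For even $q\leq m$, the $q$th moment of $v'x_i$ is the same as for independent signs. Hence $(\E|v'x_i|^q)^{1/q}\leq\sqrt{2q}\,|v|$ for $1\leq q\leq m$. For $q>m$, we have $|v'x_i|\leq\sqrt p\,|v|\leq q^{1/\alpha}|v|$.

The sum $X$ takes at most $(2p)^{mn}$ values. Define $\|y\|:=\max_z|z'y|/|z|$, where $z$ runs over the nonzero ones. Then $\|X\|=|X|$, so $\E\|X\|^2=p$. On the other hand, $\E\|Y\|^2\leq Cmn\log p=o(p)$. Under any coupling, $\E[X'Y]\leq\E[|X|\,\|Y\|]=o(p)$, which proves (b). \qed

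\section{Proofs for Sections \ref{sec:boot} and \ref{sec:max}}\label{app:rest}

\subsection{Proof of Theorem \ref{thm:boot}}

We may assume that $n$ exceeds a universal constant. Let $e_i:=(e_{i1},\dots,e_{iK})'$, let $\bar e$ be their mean, and put $a_i:=(1,(e_i-\bar e)')'$. The stacked vector $(X^{(0)},\dots,X^{(K)})$ equals $n^{-1/2}\sum_ia_i\otimes x_i$. Given the multipliers, its covariance is $A\otimes\Sigma$, where $A:=n^{-1}\sum_ia_ia_i'$.

With probability at least $1-C/n$,
\begin{equation}\label{eq:event}
\|A-I\|_{\op}\leq C\sqrt{\frac{K+\log n}n}\leq\frac12,\qquad \frac1n\sum_i|a_i|^4\leq CK^2 .
\end{equation}
The first bound is the usual estimate for a Wishart matrix \cite[Theorem II.13]{DS}. The second follows from Chebyshev's inequality for $n^{-1}\sum_i|e_i|^4$ and from $\sum_i|e_i-\bar e|^4\leq16\sum_i|e_i|^4$.

Fix multipliers that satisfy (\ref{eq:event}). For $v=(v_0,\dots,v_K)$, we have $v'(a_i\otimes x_i)=u'x_i$ with $u:=\sum_la_{il}v_l$. By the Cauchy--Schwarz inequality,
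\[
u'\Sigma u\leq|a_i|^2\sum_lv_l'\Sigma v_l\leq2|a_i|^2\,v'(A\otimes\Sigma)v .
\]
Thus the vectors $a_i\otimes x_i$ satisfy (SG) with constants $\sqrt2|a_i|B$, whose fourth powers have average at most $CK^2B^4$. Theorem~\ref{thm:main} and Comment~\ref{rem:meas} provide a conditional coupling with $\tilde{\mathbf Y}\sim N(0,A\otimes\Sigma)$. Apply (\ref{eq:main}) with $q=2\log n$ to the seminorm of the $l$th block, which has rank at most $p$. This gives $\|X^{(l)}-\tilde Y^{(l)}\|_{(q)}\leq CK^2\eps_n$.

Set $\mathbf Y:=(A^{-1/2}\otimes I)\tilde{\mathbf Y}$. Off the event (\ref{eq:event}), draw $\mathbf Y\sim N(0,I\otimes\Sigma)$ independently. The blocks $Y^{(l)}$ of $\mathbf Y$ are then independent $N(0,\Sigma)$ vectors. On (\ref{eq:event}), the vector $\tilde Y^{(l)}-Y^{(l)}$ is conditionally $N(0,t^2\Sigma)$ with $t\leq\|A^{1/2}-I\|_{\op}\leq\|A-I\|_{\op}$. Its conditional $(q)$-norm is therefore also at most $CK^2\eps_n$. Markov's inequality and a union bound over $l$ prove the first claim.

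Let $c^*$ be the $j$th largest of $\psi(Y^{(1)}),\dots,\psi(Y^{(K)})$. By exchangeability,
\[
\Pr(\psi(Y^{(0)})>c^*)\leq\alpha\leq\Pr(\psi(Y^{(0)})\geq c^*).
\]
With probability at least $1-C/n$, the differences $\psi(X)-\hat c$ and $\psi(Y^{(0)})-c^*$ are within $2\eps$ of each other. This gives (\ref{eq:size}). It also gives (\ref{eq:size2}), because $c^*$ is independent of $Y^{(0)}$. \qed

\subsection{Proof of Theorem \ref{thm:max}}

\textit{Upper bound.} Let $\mathcal V$ be finite and take $\|y\|:=\max_{v\in\mathcal V}|v'y|$. Then $\sigma=1$ and $\E\|Y\|=w\geq\sqrt{2/\pi}$. By Corollary~\ref{cor:main}(a), the two maxima differ by at most $C\eps_n$ outside an event of probability $n^{-2}$. Lemma~\ref{lem:anti} gives $\rho_{\mathcal V}\leq Cw\eps_n+n^{-2}$, which implies the stated bound. For general $\mathcal V$, pass to the limit along increasing finite subsets whose union is dense in $\mathcal V$.

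\textit{Lower bound.} Let $N:=\lceil\exp(w_n^2)\rceil$ and $\delta:=w_n^{-2}$. By Hoeffding's inequality for random sign vectors, there are $N$ unit vectors in dimension at most $C\delta^{-2}\log N\leq Cn^3$ whose pairwise inner products lie in $[-\delta,\delta]$. Append a common coordinate $\sqrt\delta$ and normalize. This gives a set $\mathcal V$ of unit vectors with pairwise inner products in $[0,2\delta]$.

Let $M$ be the maximum of $N$ independent standard normal variables. Then $M=\mu_n+O_{\Pr}(1/w_n)$ for a deterministic sequence $\mu_n\sim\sqrt2\,w_n$. By Slepian's inequality, $Z:=\max_{v\in\mathcal V}v'G$ is stochastically between $\sqrt{1-2\delta}\,M+\sqrt{2\delta}\,\gamma$ and $M$, where $\gamma$ is an independent standard normal variable. Hence $Z=\mu_n+O_{\Pr}(1/w_n)$, and $w$ is of order $w_n$.

Take $x_i:=\sqrt{1+\epsilon_i}\,G_i$, with independent random signs $\epsilon_i$ and standard Gaussian vectors $G_i$. Then $\Sigma=I$ and $B=\sqrt2$. With $U:=n^{-1/2}\sum_i\epsilon_i$ independent of $Z$,
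\[
\max_{v\in\mathcal V}v'X\eqd(1+U/\sqrt n)^{1/2}Z .
\]
Subtract $\mu_n$ and divide by $\mu_n/(2\sqrt n)$. Since $w_n^2/\sqrt n\to\infty$, this maximum converges in law to $N(0,1)$, while the Gaussian maximum $Z$ converges in probability to zero. Thus $\liminf_n\rho_{\mathcal V}\geq1/2$. \qed

\end{document}
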